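\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\upi}{\underline{\pi}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Killing the obstructions for equivariant fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group and $\cF=\{F_H\}$ a compatible family of finite $H$-CW-complexes. G\"u\c{c}l\"ukan \.Ilhan described the obstructions to constructing $G$-fibrations with fiber type $\cF$ over a base with simply connected fixed point sets. We remove the hypothesis on the base and determine when fiber joins kill all the obstructions. This happens for $\cF$ and its joins, over all finite dimensional bases, if and only if every fixed point set of every $F_H$ is empty, acyclic, or a homology sphere. As an application, every finite group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $O(r^2)$ spheres. For solvable groups $O(r\log r)$ spheres suffice.
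\end{abstract}
\maketitle

\section{Introduction}\label{sect:intro}

The rank of a finite group $G$ is the largest $r$ such that $G$ contains $(\bZ/p)^r$ for some prime $p$. By a theorem of Swan \cite{Swan}, a group of rank one acts freely on a finite complex with the homotopy type of a sphere. The work of Benson and Carlson \cite{BC} led to the conjecture that a group of rank $r$ acts freely on a finite complex with the homotopy type of a product of $r$ spheres. This is known for $p$-groups of rank two (Adem--Smith \cite{AS}), for $\mathrm{Qd}(p)$-free groups of rank two (Jackson \cite{Jackson}), and for $p$-groups of rank three with $p$ odd (Klaus \cite{Klaus}). It is open for the rank two group $\mathrm{Qd}(p)=(\bZ/p)^2\rtimes SL_2(p)$; see \cite{HYsurvey}. For an arbitrary group, \"Unl\"u and Yal\c{c}\i n \cite{UY} showed that $f+1$ spheres suffice, where $f=\max_{g\ne1}\dim V^g$ for a faithful complex representation $V$. The number $f$ is not bounded in terms of the rank.

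The usual way to add a sphere to such a product goes back to Connolly and Prassidis \cite{CP}. One builds a $G$-fibration with prescribed fibers one skeleton at a time, and passes to a fiber join whenever an obstruction appears. G\"u\c{c}l\"ukan \.Ilhan \cite[Theorem 1.1]{GI} identified the obstructions as Bredon cohomology classes. Her theorem allows any compatible family of finite complexes as fibers. It assumes that the fixed point sets of the base are simply connected and that the fibration is already given over the $2$-skeleton, and it does not say when the obstructions vanish. Joins are known to kill them when the fibers are spheres with free action \cite{CP}, or unit spheres of complex representations (\cite{Klaus}, \cite[Section 4]{UY}; see \cite{LO} for vector bundles).

In this paper we treat arbitrary bases and find exactly the fibers for which joins succeed. Let $\cH$ be a family of subgroups of $G$, closed under conjugation and passage to subgroups. Call a compatible family $\cF=\{F_H\}_{H\in\cH}$ \emph{spherical} if each $F_H$ is a finite $H$-CW-complex and, for each $K\le H$, the space $F_H^K$ is empty or has the integral homology of a point or a sphere. No relation between the dimensions of these spheres is required. We write $\cF^{*k}$ for the family of $k$-fold joins and $\xi^{*k}$ for the $k$-fold fiber join of a $G$-fibration $\xi$. For a $G$-CW-pair $(B,A)$, let $B_n$ be the union of $A$ and the $n$-skeleton of $B$. Extensions of a fibration are always required to keep its fiber type.

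\begin{thm}\label{thm:main}
Let $G$ be a finite group, $\cF=\{F_H\}_{H\in\cH}$ a compatible family of $H$-CW-complexes, and $(B,A)$ a $G$-CW-pair with isotropy subgroups in $\cH$.
\begin{enumerate}
\item A $G$-fibration $\xi$ over $B_n$ with fiber type $\cF$, where $n\ge2$, determines a local coefficient system $\upi_n(\xi)$ on $B$ and a cocycle $\alpha_\xi\in C_G^{n+1}(B,A;\upi_n(\xi))$. The fibration $\xi$ extends over $B_{n+1}$ if and only if $\alpha_\xi=0$. Its restriction to $B_{n-1}$ extends over $B_{n+1}$ if and only if $[\alpha_\xi]=0$.
\item Suppose that $\cF$ is spherical and $\dim B\le d$. There is an integer $k\ge 1$, depending only on $\cF$ and $d$, such that $\xi^{*k}$ extends over $B$ for every $G$-fibration $\xi$ over $A$ with fiber type $\cF$.
\item Suppose that the $F_H$ are finite and $\cF$ is not spherical. Then for some $H\in\cH$ there is a $G$-fibration over $G/H\times\bS^1$ with fiber type $\cF^{*2}$, no fiber join of which extends over $G/H\times\bD^2$.
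\end{enumerate}
If $B$ and the $F_H$ are finite, the total spaces of the extensions in (1) and (2) are $G$-homotopy equivalent to finite $G$-CW-complexes.
\end{thm}

Joins of a spherical family are spherical. So (2) and (3) say that $\cF$ is spherical precisely when fiber joins solve every finite dimensional extension problem for all the fiber types $\cF^{*j}$. Part (2) also gives a classification up to joins.

\begin{cor}\label{cor:class}
Let $\cF$ be spherical and let $B$ be a finite dimensional $G$-CW-complex with isotropy subgroups in $\cH$. For some $k$ there is a $G$-fibration over $B$ with fiber type $\cF^{*k}$. If $\xi$ and $\eta$ are $G$-fibrations over $B$ with fiber type $\cF$, then $\xi^{*k}$ and $\eta^{*k}$ are $G$-fiber homotopy equivalent for some $k$.
\end{cor}

For $G\neq 1$, let $h(G)$ be the least $s$ such that $G$ acts freely, cellularly and trivially on homology on a finite CW-complex homotopy equivalent to a product of $s$ simply connected spheres.

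\begin{thm}\label{thm:actions}
There is an absolute constant $C$ such that $h(G)\le Cr^2$ for every finite group $G$ of rank $r\ge1$. If $G$ is solvable, then $h(G)\le r(5\log_2r+7)$. If $G$ is a $p$-group, then $h(G)\le r(\lceil\log_2r\rceil+2)$, and the last $2$ may be replaced by $1$ when $p$ is odd.
\end{thm}

By a theorem of Davis \cite[Theorem 1]{Davis}, $G$ then acts smoothly, freely and trivially on homology on a product of $h(G)+1$ standard spheres. To our knowledge, no bound on $h(G)$ in terms of the rank alone was known. We do not prove the conjectured bound $r$, and the results quoted above are sharper in the cases they cover.

Part (1) of Theorem \ref{thm:main} follows formally from a classifying space of the kind constructed by Waner \cite{Waner} and classical obstruction theory. The substance of the theorem is in (2) and (3). The proof of (2) follows the plan of \cite{CP, Klaus, UY}: the homotopy groups of the monoid of self equivalences are finite, and the $m$-fold join multiplies by $m$. The second step needs permutations of the join factors to be equivariantly homotopic to the identity. For linear spheres this comes from the connectedness of unitary groups, and \cite[Remark 2.7]{UY} points out the difficulty for other fibers. We show that the group of homotopy classes of self equivalences is solvable. The alternating groups of degree at least five then map trivially to it, and this is enough.

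Theorem \ref{thm:actions} uses Corollary \ref{cor:class} only for linear fibers. Its new ingredient is the choice of fiber types, which is made along a normal series of $G$. The bound $Cr^2$ depends on the classification of finite simple groups; the other bounds do not.

Section \ref{sect:fib} collects the facts we need about $G$-fibrations. Section \ref{sect:joins} studies self equivalences of joins. Theorem \ref{thm:main} is proved in Section \ref{sect:constr} and Theorem \ref{thm:actions} in Section \ref{sect:actions}.

\section{Equivariant fibrations}\label{sect:fib}

The material in this section is standard. A \emph{$G$-fibration} is a $G$-map $\xi:E\to B$ with the homotopy lifting property for all $G$-spaces. We write $\Aut_H(F)$ for the monoid of self $H$-homotopy equivalences of $F$, based at the identity.

\begin{defin}
A family $\cF=\{F_H\}_{H\in\cH}$ of $H$-CW-complexes is \emph{compatible} if, whenever $a^{-1}Ha\le K\in\cH$, the space $F_K$ with $H$ acting through $h\mapsto a^{-1}ha$ is $H$-homotopy equivalent to $F_H$. A $G$-fibration $\xi$ has \emph{fiber type} $\cF$ if $G_b\in\cH$ and $\xi^{-1}(b)\simeq_{G_b}F_{G_b}$ for every point $b$ of the base.
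\end{defin}

All bases are $G$-CW-complexes. The total space of a $G$-fibration has the $G$-homotopy type of a $G$-CW-complex if and only if each fiber has the $G_b$-homotopy type of a $G_b$-CW-complex \cite[Section 3.4]{MS}. Classifying spaces for $G$-fibrations are due to Waner \cite{Waner}. We use the following version.

\begin{prop}\label{prop:BF}
There is a $G$-CW-complex $B\cF$ such that $[B,B\cF]_G$ is in natural bijection with the set of $G$-fiber homotopy classes of $G$-fibrations over $B$ with fiber type $\cF$. For $H\in\cH$, the space $B\cF^H$ is weakly equivalent to $B\Aut_H(F_H)$.
\end{prop}

\begin{proof}
By Elmendorf's theorem \cite{Elm}, the $\infty$-category $\mathcal S_G$ of $G$-CW-complexes is that of presheaves on the orbit category. Hence $B\mapsto(\mathcal S_G)_{/B}$ takes colimits to limits \cite[Theorem 6.1.3.9]{Lurie}. Let $\Psi(B)$ be the $\infty$-groupoid of objects over $B$ whose homotopy fibers have type $\cF$. This condition is tested on maps from orbits, and a map from an orbit to a colimit factors up to homotopy through one of the terms. So $\Psi$ also takes colimits to limits. By compatibility, $\Psi(G/H)$ is $B\Aut_H(F_H)$ for $H\in\cH$, and it is empty for other $H$. Thus $\Psi$ is represented by its restriction to the orbit category, which we call $B\cF$.

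Every object over $B$ is represented by a mapping path fibration. A $G$-homotopy equivalence over $B$ between $G$-fibrations is a $G$-fiber homotopy equivalence \cite[Section 2]{GI}. So $\pi_0\Psi(B)$ is the set in the statement.
\end{proof}

\begin{lem}\label{lem:extend}
Let $\xi$ be a $G$-fibration over $A$ with classifying map $\phi:A\to B\cF$. Then $\xi$ extends over $B$ if and only if $\phi$ does.
\end{lem}

\begin{proof}
If $\xi$ extends, then $\phi$ extends up to $G$-homotopy, and hence extends. Conversely, an extension of $\phi$ gives a $G$-fibration $\eta$ over $B$ such that $\eta|_A$ is $G$-fiber homotopy equivalent to $\xi$. Let $Z=A\times I\cup B$ be the mapping cylinder, with $A\times\{1\}$ glued to $A$. By the equivariant form of Tulley's theorem \cite[Theorem 3.1, Corollary 3.6]{GI}, there is a $G$-fibration over $Z$ which equals $\xi$ over $A\times\{0\}$ and $\eta$ over $B$. The homotopy extension property gives a $G$-map $B\to Z$ sending $a\in A$ to $(a,0)$. The pullback along this map extends $\xi$.
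\end{proof}

\begin{lem}\label{lem:finite}
Let $\xi:E\to B$ have fiber type $\cF$, with all $F_H$ finite. If $B$ is finite (finite dimensional), then $E$ is $G$-homotopy equivalent to a finite (finite dimensional) $G$-CW-complex.
\end{lem}

\begin{proof}
The pushout which attaches the $n$-cells of $B$ pulls back along $\xi$ to a homotopy pushout. So, up to $G$-homotopy, each orbit of $n$-cells with isotropy group $H$ attaches a copy of $G\times_H(\bD^n\times F_H)$ along $G\times_H(\bS^{n-1}\times F_H)$. Make the attaching maps cellular and use induction on $n$.
\end{proof}

The \emph{fiber join} of $E_1\to B$ and $E_2\to B$ is the $G$-fibration given by the homotopy pushout of $E_1\leftarrow E_1\times_BE_2\to E_2$ over $B$. Up to $G$-fiber homotopy equivalence it is associative and commutes with pullback. Let $F$ be a finite $H$-CW-complex and put
\[
\Delta_m:\Aut_H(F)\to\Aut_H(F^{*m}),\qquad \Delta_m(f)=f*\dots*f.
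\]
If an $H$-fibration over a base with trivial action is classified by a map $\phi$ to $B\Aut_H(F)$, then its $m$-fold fiber join is classified by $B\Delta_m\circ\phi$ \cite[Lemma 2.5]{UY}.

\section{Self equivalences of joins}\label{sect:joins}

Call a finite $H$-CW-complex $F$ \emph{$N$-spherical} if each $F^K$ is empty, contractible, or homotopy equivalent to a sphere $\bS^t$ with $t+1$ a positive multiple of $N$. A join of three or more nonempty complexes is simply connected. So if $\cF$ is spherical and $N\ge3$, then $F_H^{*k}$ is $N$-spherical for every positive multiple $k$ of $N$.

Throughout this section $d\ge0$, $\ell=\lfloor\log_2|H|\rfloor$, $N\ge d+\ell+4$ is even, and $F$ is $N$-spherical. Our goal is the following.

\begin{thm}\label{thm:kill}
For $0\le i\le d$ the group $\pi_i\Aut_H(F)$ is finite. If $m\ge5$ is a multiple of its order, then $\Delta_m$ induces the trivial homomorphism on $\pi_i$.
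\end{thm}

We may assume $F\neq\emptyset$. We use the orbit category on the subgroups $K$ with $F^K\ne\emptyset$. These fixed point sets are simply connected, so there are coefficient systems $\upi_t:K\mapsto\pi_t(F^K)$ for $t\geq 1$. Put $\underline H_t:K\mapsto H_t(F^K;\bQ)$. The first assertion of the next lemma, and its proof, are essentially those of \cite[Section 3]{UY}. Finiteness of the higher homotopy groups for linear spheres is due to Klaus \cite{Klaus}; see also \cite{Libman}.

\begin{lem}\label{lem:rational}
For $1\le i\le d$ the Bredon cohomology group $H_H^{t-i}(F;\upi_t)$ is finite. The evaluation map $H_H^t(F;\upi_t)\to\Hom(\underline H_t,\upi_t\otimes\bQ)$ has finite kernel.
\end{lem}

\begin{proof}
The cohomology groups are finitely generated, so we may tensor with $\bQ$. All the spheres involved have odd dimension. By Serre's theorem $\upi_t\otimes\bQ=0$ unless $t+1$ is a positive multiple of $N$, which we now assume. Consider the universal coefficient spectral sequence
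\[
\mathrm{Ext}^a(\underline H_b,\upi_t\otimes\bQ)\Longrightarrow H_H^{a+b}(F;\upi_t\otimes\bQ).
\]
Chains of subgroups of $H$ have length at most $\ell$, so rational coefficient systems have projective dimension at most $\ell$ \cite[Proposition 17.31]{Luck}. A nonzero term therefore has $a\le\ell$, and either $b=0$ or $N\mid b+1$. Suppose that $a+b=t-i$ with $0\le i\le d$. Then $b\neq0$, because $t-i\ge N-1-d>\ell$. Hence $N$ divides $t-b=a+i<N$, and so $a=i=0$. Both assertions follow.
\end{proof}

\begin{prop}\label{prop:solvable}
The group $\pi_0\Aut_H(F)$ is finite and solvable.
\end{prop}

\begin{proof}
Let $\Gamma$ be the normal subgroup acting trivially on the homology of every $F^K$. The quotient by $\Gamma$ embeds in a finite product of copies of $\{\pm1\}$. Let $\Gamma_s\le\Gamma$ be the stabilizer of the $H$-homotopy class of the inclusion $F^{(s)}\to F$ of the $s$-skeleton. Then $\Gamma_1=\Gamma$ by simple connectivity, and $\Gamma_s=1$ for $s\ge\dim F$. It suffices to show, for $s\geq 2$, that $\Gamma_s$ has finite index in $\Gamma_{s-1}$ and contains its commutator subgroup.

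Let $M$ be the monoid of self equivalences which represent elements of $\Gamma$ and fix $F^{(s-1)}$ pointwise. It maps onto $\Gamma_{s-1}$ by the homotopy extension property. For $f,g\in M$ there is a difference cochain $D(f,g)\in C_H^s(F;\upi_s)$ \cite[Chapter II]{Bredon}. It is a cocycle, since $f$ and $g$ are defined on all of $F$. If it is a coboundary, then $f$ and $g$ are $H$-homotopic on $F^{(s)}$. Put $\gamma(f)=[D(f,\mathrm{id})]$. By additivity of difference cochains,
\begin{equation}\label{eq:coset}
\gamma(f)=\gamma(g)\quad\Longrightarrow\quad[g]^{-1}[f]\in\Gamma_s .
\end{equation}
Each $f^K$ is homotopic to the identity, so $f$ acts trivially on $\upi_s$. Since
\[
D(fg,\mathrm{id})=D(fg,f)+D(f,\mathrm{id})=f_*D(g,\mathrm{id})+D(f,\mathrm{id}),
\]
we get $\gamma(fg)=\gamma(f)+\gamma(g)=\gamma(gf)$. By \eqref{eq:coset}, all commutators of $\Gamma_{s-1}$ lie in $\Gamma_s$.

Let $z$ be an $s$-cycle of $F^K$. The Hurewicz map sends the value of $D(f,\mathrm{id})$ on $z$ to $\pm(f_*[z]-[z])=0$. The rational Hurewicz map of $F^K$ is injective, so $\gamma(f)$ lies in the finite kernel of Lemma \ref{lem:rational}. By \eqref{eq:coset}, the index of $\Gamma_s$ in $\Gamma_{s-1}$ is finite.
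\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kill}]
For $i\ge1$, filtering $F$ by skeleta gives a finite filtration of $\pi_i\Aut_H(F)$ whose quotients are subquotients of the groups $H_H^{t-i}(F;\upi_t)$. This is the equivariant Federer spectral sequence of M\o ller \cite{Moller}; see \cite[Theorem 3.4]{UY}. Finiteness now follows from Lemma \ref{lem:rational} and Proposition \ref{prop:solvable}.

Let $\iota_j:\Aut_H(F)\to\Aut_H(F^{*m})$ be given by acting on the $j$-th factor. The map $\Delta_m$ is the pointwise product $\iota_1\cdots\iota_m$. Writing all homotopy groups multiplicatively, we have $\Delta_{m*}(x)=\prod_j\iota_{j*}(x)$.

The alternating group $A_m$ acts on $F^{*m}$ by $H$-homeomorphisms permuting the factors. The complex $F^{*m}$ is again $N$-spherical, so $\pi_0\Aut_H(F^{*m})$ is solvable. Since $A_m$ is perfect, each of its elements is $H$-homotopic to the identity. Now $\iota_j=\tau\iota_1\tau^{-1}$ for a suitable $\tau\in A_m$, so $\iota_j$ is freely homotopic to $\iota_1$. The identity component of a topological monoid is a simple space. Hence $\iota_{j*}=\iota_{1*}$, and $\Delta_{m*}(x)=\iota_{1*}(x^m)=1$.
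\end{proof}

\section{Constructing $G$-fibrations}\label{sect:constr}

We use Bredon cohomology with local coefficients as in \cite{Moller} and \cite[Section 3]{UY}. A $G$-map $G/H\to G/K$, $H\mapsto aK$, induces the translation $\bar a:B^K\to B^H$. A \emph{local coefficient system} $M$ on $B$ consists of local systems $M_H$ on the spaces $B^H$, together with functorial maps $M_K\to\bar a^*M_H$. An element of $C_G^n(B,A;M)$ is a family of cellular cochains $c_H\in C^n(B^H,A^H;M_H)$ compatible with these maps. It is determined by the values $c_{G_\sigma}(\sigma)$ on one cell $\sigma$ from each orbit of $n$-cells outside $A$, and these values may be chosen freely.

Let $n\ge2$, and let $\xi$ be a $G$-fibration over $B_n$ with classifying map $\phi:B_n\to B\cF$. For $b\in B_n^H$ put
\[
\upi_n(\xi)_H(b)=\pi_n(B\cF^H,\phi(b))\cong\pi_{n-1}\Aut_H(\xi^{-1}(b)).
\]
Change of base point and the $G$-action on $B\cF$ make this a local coefficient system on $B_n$. The inclusions $B_n^H\subseteq B^H$ induce equivalences of fundamental groupoids, so it extends to $B$.

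\begin{proof}[Proof of Theorem \ref{thm:main}]
The final sentence of the theorem is Lemma \ref{lem:finite}.

(1) Apply classical obstruction theory with local coefficients \cite{Olum} to each map $\phi^H:B_n^H\to B\cF^H$. It gives a cocycle whose value on an $(n+1)$-cell is the class of the composite of $\phi^H$ with the attaching map. These cocycles are natural for the translations $\bar a$, so they form a cocycle $\alpha_\xi=\alpha(\phi)$ in $C_G^{n+1}(B,A;\upi_n(\xi))$. Extending $\phi$ over the orbit of a cell $\sigma$ is the same as extending $\phi^{G_\sigma}$ over $\sigma$. Hence $\phi$ extends over $B_{n+1}$ if and only if $\alpha(\phi)=0$.

Let $\phi':B_n\to B\cF$ agree with $\phi$ on $B_{n-1}$. Since $B_1\subseteq B_{n-1}$, the two maps define the same local coefficient system. The classical difference cochains are also natural, and they form a cochain $D(\phi,\phi')$ with $\delta D(\phi,\phi')=\alpha(\phi)-\alpha(\phi')$. Every cochain $c\in C_G^n(B,A;\upi_n(\xi))$ arises in this way. Indeed, on one $n$-cell $\tau$ from each orbit outside $A$, change $\phi^{G_\tau}$ relative to the boundary so that the difference is $c_{G_\tau}(\tau)$, and extend equivariantly. Therefore $[\alpha(\phi)]=0$ if and only if $\alpha(\phi')=0$ for some $\phi'$, that is, if and only if $\phi|_{B_{n-1}}$ extends over $B_{n+1}$. Lemma \ref{lem:extend} turns both conclusions into the required statements about $\xi$.

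(2) We may assume $d\ge1$. Choose an even integer $k_1\ge d+\log_2|G|+4$. For $1\le n<d$ define $k_{n+1}=k_nm_n$, where $m_n\ge5$ is a common multiple of the orders of the groups $\pi_{n-1}\Aut_H(F_H^{*k_n})$, $H\in\cH$. These groups are finite by Theorem \ref{thm:kill}, and the $k_n$ depend only on $\cF$ and $d$.

We show by induction that $\xi^{*k_n}$ extends over $B_n$. For $n=1$ this follows from Lemma \ref{lem:extend}, because the $H$-fixed point set of the classifying space is nonempty and connected for every $H\in\cH$. Let $\eta$ be an extension of $\xi^{*k_n}$ over $B_n$, where $n<d$, and let $\sigma$ be an $(n+1)$-cell outside $A$ with isotropy group $H$. The pullback of $\eta$ along the attaching map of $\sigma$ is classified by a map $\bS^n\to B\Aut_H(F_H^{*k_n})$, which we may take to be based. Its composite with $B\Delta_{m_n}$ is null homotopic by Theorem \ref{thm:kill}. Thus $\eta^{*m_n}$ is trivial over every attaching sphere, and its classifying map extends over $B_{n+1}$. The restriction of this map to $A$ classifies $\xi^{*k_{n+1}}$, so Lemma \ref{lem:extend} completes the induction. Take $k=k_d$.

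(3) Choose $K\le H\in\cH$ such that $F_H^K$ is nonempty and its total reduced integral homology is neither $0$ nor $\bZ$. This homology has torsion or has rank at least two. So for some field $\Bbbk$, the space $W=\widetilde H_*(F_H^K;\Bbbk)$ contains linearly independent homogeneous elements $x$ and $y$. Let $T\to\bS^1$ be the mapping torus of the map which interchanges the factors of $F_H*F_H$, and let $\xi:G\times_HT\to G/H\times\bS^1$ be the induced $G$-fibration.

The $K$-fixed points of $\xi^{*k}$ over $\{H\}\times\bS^1$ form a fibration whose fiber has reduced homology $W^{\otimes2k}$, up to a shift of degrees. The monodromy sends $(x\otimes y)^{\otimes k}$ to $\pm(y\otimes x)^{\otimes k}$. It is not the identity, so $\xi^{*k}$ does not extend over $G/H\times\bD^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
Apply Theorem \ref{thm:main}(2) to the pairs $(B,\emptyset)$ and $(B\times I,B\times\partial I)$.
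\end{proof}

\begin{remark}
When the $B^H$ are simply connected, the local systems are constant, with the values $\pi_n(B\Aut_H(F_H))$ used in \cite{GI}. Even then, the structure maps must be those supplied by $\xi$. For example, let $G=\bZ/2$ act freely on $B=\bS^\infty$, and let it act on the fiber of $B\times\bS^1$ either trivially or by a reflection. The two fibrations have the same fiber type, but $G$ acts on $\upi_2=\bZ$ by $+1$ in the first case and by $-1$ in the second.
\end{remark}

\section{Free actions on products of spheres}\label{sect:actions}

We first reduce Theorem \ref{thm:actions} to a problem about class functions. Call a class function on a finite group \emph{positive} if it is a nonzero combination of irreducible characters with nonnegative rational coefficients. Write $\langle\chi\rangle_H$ for the average of $\chi$ over $H$. A \emph{$p$-family} is a nonempty family of $p$-subgroups of $G$.

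\begin{defin}
Let $\cH$ be a $p$-family and $\chi$ a class function on $G$ which is positive on each member of $\cH$. A \emph{step} replaces $\cH$ by the $p$-family
\[
\cH[\chi]=\{H\in\cH:\langle\chi\rangle_H>0\}.
\]
We say that $\cH$ \emph{reduces to $\cH'$ in $s$ steps} if some sequence of $s$ steps leads from $\cH$ to a subfamily of $\cH'$. Let $\lambda_p(G)$ be the least number of steps in which the family of all $p$-subgroups reduces to $\{1\}$.
\end{defin}

A sequence of steps for $\cH$ can be applied to any subfamily, so reductions can be composed. The function $\chi=1$ gives a step which changes nothing.

The next proposition combines known devices. The contractible base with prime power isotropy is used as in \cite[Section 3]{HY}, and killing a finiteness obstruction by joins goes back to \cite{Swan}.

\begin{prop}\label{prop:steps}
If $G\ne1$, then $h(G)\le\max_p\lambda_p(G)$.
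\end{prop}

\begin{proof}
Let $s$ be the maximum. For each $p$ dividing $|G|$, choose steps $\cH_{p,i}=\cH_{p,i-1}[\chi_{p,i}]$, $1\le i\le s$, leading from the family of all $p$-subgroups to $\{1\}$. After scaling, we may assume that $\chi_{p,i}$ restricts to a character of each member of $\cH_{p,i-1}$ and that $\chi_{p,i}(1)$ does not depend on $p$. Put $\cH_i=\bigcup_p\cH_{p,i}$.

There is a finite dimensional contractible $G$-CW-complex $X_0$ whose isotropy groups have prime power order (\cite[Proposition 3.1]{LN}, \cite[Theorem 2.1]{HY}). Suppose that $X_{i-1}$ is finite dimensional and has isotropy groups in $\cH_{i-1}$. The functions $\chi_{p,i}$ define unitary representations $V_H$, $H\in\cH_{i-1}$, whose unit spheres form a compatible spherical family. By Corollary \ref{cor:class}, there is a $G$-fibration $\xi$ over $X_{i-1}$ with fiber type $\{S(V_H^{\oplus k})\}$ for some $k$. By the same corollary for the trivial group, we may pass to a fiber join and assume that $\xi$ is nonequivariantly fiber homotopy trivial. After a further join with a large even number of factors, the fiber dimension $n_i$ exceeds $\dim X_{i-1}+1$, and $\xi$ is orientable over the Borel construction of $X_{i-1}$.

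Let $X_i$ be a finite dimensional model of the total space (Lemma \ref{lem:finite}). Then $X_i\simeq X_{i-1}\times\bS^{n_i}$. If $H$ fixes a point of $X_i$, then $H\in\cH_{i-1}$ and $V_H^H\ne0$, so $H\in\cH_i$. By the Gysin sequence, each homology group of $X_i$ is isomorphic as a $G$-module to a homology group of $X_{i-1}$. Thus $X_s$ has all the required properties except finiteness.

Let $\xi$ be the last fibration and $Y_m$ a finite dimensional model of the total space of $\xi^{*m}$. Any $Y_m$ can serve as $X_s$. It is free, simply connected and has finitely generated homology. So it has a finiteness obstruction $\sigma(Y_m)\in\widetilde K_0(\bZ G)$, which vanishes if and only if $Y_m$ is $G$-homotopy equivalent to a finite free complex \cite{Wall}. Now $Y_{m+1}$ is the homotopy pushout of $Y_m\leftarrow Z\to Y_1$, where $Z\to Y_1$ is the pullback of $\xi^{*m}$. This fibration is oriented and its fiber is an odd dimensional sphere. By the Thom isomorphism, the cone of $C_*(Z)\to C_*(Y_1)$ is $\bZ G$-chain equivalent to an even suspension of $C_*(Y_1)$. Hence $\sigma(Z)=0$, and $\sigma(Y_m)=m\sigma(Y_1)$ by additivity. The group $\widetilde K_0(\bZ G)$ is finite \cite{Swan2}, so $\sigma(Y_m)=0$ for some $m$.
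\end{proof}

All our steps come from the following lemma. It extends both the fixity argument of \cite{UY} and the class function which Klaus \cite[Section 4]{Klaus} uses for abelian isotropy groups.

\begin{lem}\label{lem:count}
Let $\cH$ be a $p$-family and $T\subseteq G$ a union of conjugacy classes which meets each $H\in\cH$ in a subgroup. Let $\psi$ be a class function on $G$ which is positive on each $T\cap H$. Suppose that the numbers $\langle\psi\rangle_{T\cap H}$ with $T\cap H\ne1$ are less than $\psi(1)$ and take at most $s$ values. Then $\cH$ reduces to $\{H\in\cH:T\cap H=1\}$ in $s$ steps. In particular, this conclusion holds if $|T\cap H|\le p^s$ for all $H\in\cH$.
\end{lem}

\begin{proof}
If there are no such values, there is nothing to prove. Otherwise let $v$ be the least one, and let $\chi$ equal $\psi-v$ on $T$ and $0$ elsewhere. For $H\in\cH$, the subgroup $K=T\cap H$ is normal in $H$. The function $\psi-v$ on $K$ is positive and invariant under conjugation by $H$. Hence
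\[
\chi|_H=\frac{1}{|H:K|}\,\mathrm{Ind}_K^H(\psi-v),\qquad
\langle\chi\rangle_H=\frac{\langle\psi\rangle_K-v}{|H:K|}.
\]
So $\chi$ defines a step, and the value $v$ does not occur on $\cH[\chi]$. Now use induction on $s$. For the last assertion take $\psi$ to be the characteristic function of $\{1\}$, for which $\langle\psi\rangle_K=1/|K|$.
\end{proof}

From now on we fix a prime $p$ and an integer $r\ge1$ which is at least the $p$-rank of $G$. Put $\mu=\lceil\log_2r\rceil$ for odd $p$, and $\mu=\lceil\log_2r\rceil+1$ for $p=2$. Estimates of the following kind are due to Thompson and Laffey (see \cite[III.12]{Huppert} and \cite{Laffey}). We include a proof of the form we need.

\begin{lem}\label{lem:pgroup}
Let $P$ be a $p$-group of rank at most $r$ and exponent dividing $p^e$. Then the elements of order $p$ in the $\mu$-th derived subgroup $P^{(\mu)}$ commute, $P$ is generated by $2r^2$ elements, and $|P|\le p^{er+2r^2}$.
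\end{lem}

\begin{proof}
Put $\mathbf p=p$ for odd $p$, and $\mathbf p=4$ for $p=2$. We use Alperin's theorem \cite[III.12.1]{Huppert}: if $A$ is maximal among the abelian normal subgroups of exponent dividing $\mathbf p$ in a $p$-group, then $A$ contains every element of order dividing $\mathbf p$ which centralizes it.

Choose such an $A$ in $P$ and let $R=C_P(A)$. The image of $P/R$ in $\Aut(A/A^p)$ is a unitriangular group of degree at most $r$. The kernel is trivial for odd $p$. For $p=2$ it embeds in the abelian group $\Hom(A,A^2)$, which has order at most $2^{r^2}$. Hence $P^{(\mu)}\le R$, which proves the first assertion, and
\[
|P:R|\le p^{r^2+r(r-1)/2}\le p^{2r^2-r}.
\]

Call a $p$-group \emph{$p$-central} if its elements of order dividing $\mathbf p$ are central. The group $R$ is $p$-central. It remains to show that every $p$-central group $R$ of exponent dividing $p^e$ satisfies
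\begin{equation}\label{eq:pcentral}
|R|\le|\Omega|^e,\qquad|R:\Phi(R)|\le|\Omega|,
\end{equation}
where $\Omega=\{x\in R:x^p=1\}$ and $\Phi$ denotes the Frattini subgroup.

Put $\bar R=R/\Omega$, and let $D/\Omega$ be maximal among its abelian normal subgroups of exponent dividing $\mathbf p$. Since $[D,D]\le\Omega\le Z(R)$ and $p$ divides $\binom{\mathbf p}{2}$, the $\mathbf p$-th power map is a homomorphism $D\to\Omega$. So for $b\in D$ and $x\in R$, the commutator $c=b^{-1}b^x$ satisfies $c^{\mathbf p}=b^{-\mathbf p}(b^{\mathbf p})^x=1$. If $p=2$, then $c$ and $b^2$ have order dividing $4$ and are central, whence $c^2=[b^2,x]=1$. In all cases $c\in\Omega$, so $D/\Omega$ is central in $\bar R$. By Alperin's theorem, $\bar R$ is $p$-central and $\bar\Omega=\{x\in\bar R:x^p=1\}$ lies in $D/\Omega$.

The $p$-th power map is a homomorphism on the preimage of $\bar\Omega$; for $p=2$ this is because the preimage is central. Its kernel is $\Omega$, so it embeds $\bar\Omega$ in $\Omega\cap\Phi(R)$. The exponent of $\bar R$ divides $p^{e-1}$, and
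\[
|R:\Phi(R)|=|\bar R:\Phi(\bar R)|\cdot|\Omega:\Omega\cap\Phi(R)|.
\]
Now \eqref{eq:pcentral} follows by induction on $e$.
\end{proof}

For $N\trianglelefteq G$, let $\cH(N)$ be the family of $p$-subgroups which meet $N$ trivially. For normal subgroups $M\le N$, let $c(M,N)$ be the least number of steps in which $\cH(M)$ reduces to $\cH(N)$. Then $\lambda_p(G)=c(1,G)$, and $c$ is subadditive along any series of normal subgroups of $G$.

\begin{prop}\label{prop:cost}
Let $M\le N$ be normal subgroups of $G$.
\begin{enumerate}
\item[(a)] If a Sylow $p$-subgroup of $N/M$ has order $p^s$, then $c(M,N)\le s$.
\item[(b)] If the $p$-elements of $N/M$ have order dividing $p^e$, then $c(M,N)\le er+2r^2$.
\item[(c)] If $N/M$ is solvable of derived length $l$, then $c(M,N)\le rl$.
\item[(d)] If $N$ is a $p$-group, then $c(1,N)\le r(\mu+1)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $H\in\cH(M)$, the group $H\cap N$ embeds in $N/M$. As a subgroup of $G$ it has rank at most $r$, however large the rank of $N/M$ may be. So (a) and (b) follow from Lemma \ref{lem:count} with $T=N$, using Lemma \ref{lem:pgroup} for (b).

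If the elements of order $p$ in each $H\cap N$ commute, then Lemma \ref{lem:count} with $T=\{g\in N:g^p=1\}$ gives $c(M,N)\le r$. Applying this to the derived series of $N/M$ proves (c). For (d), it gives $c(1,N^{(\mu)})\le r$ by Lemma \ref{lem:pgroup}, and $c(N^{(\mu)},N)\le r\mu$ by (c).
\end{proof}

For nonsolvable groups we need some standard facts about nonabelian simple groups $S$; see \cite[Theorems 2.5.1 and 2.5.12]{GLS} and \cite[Chapter 2]{KL}. With finitely many exceptions, $S$ is alternating or of Lie type. We count the Tits group among the exceptions. The group $\Out(S)$ is solvable of derived length at most $3$.

Call $S$ \emph{large classical} if $S=\widetilde S/Z$, where $Z$ consists of scalars and $\widetilde S$ is one of $SL_n(q)$, $SU_n(q^{1/2})$, $Sp_n(q)$, $\Omega_n^\epsilon(q)$, acting on its natural module $U=\bF_q^n$ with $n\ge9$. In this case $\widetilde S$ contains $SL_m(q)$, $m=\lfloor n/2\rfloor-1$, acting naturally on a subspace of $U$. Any other simple group of Lie type acts faithfully on the Lie algebra $U$ of the corresponding adjoint algebraic group, and $\dim U\le248$. In both cases the inner, diagonal and field automorphisms generate a subgroup $\Aut_0(S)$ of index at most $6$ in $\Aut(S)$, and its elements are induced by semilinear bijections of $U$.

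\begin{lem}\label{lem:simple}
Let $L$ be a quasisimple group such that $p$ divides the order of $S=L/Z(L)$. Let $\rho$ be the $p$-rank of $S$, and let $a\ge1$ be the largest rank of the image in $S$ of an abelian $p$-subgroup of $L$.
\begin{enumerate}
\item[(a)] Suppose that $S$ is of Lie type in characteristic different from $p$. There are an integer $e\ge1$ and an $\Aut(S)$-invariant function $\theta$ on $S$, positive on all $p$-subgroups, such that for every $p$-subgroup $P\ne1$,
\[
\theta(1)-\langle\theta\rangle_P\in\{e,2e,\dots,1488a^2e\}.
\]
\item[(b)] Otherwise the $p$-elements of $S$ have order dividing $p^e$, where $e=O(\log2\rho)$ with an absolute implied constant.
\end{enumerate}
\end{lem}

\begin{proof}
(b) The finitely many exceptions can be ignored. If $S=A_n$, then $\rho\ge\lfloor n/p\rfloor-1$, so a $p$-element has order at most $n<p(\rho+2)$. If $S$ is large classical in characteristic $p$, then the unipotent matrices of $SL_m(q)$ which differ from the identity only in the first row show that $\rho\ge m-1$. So every $S$ of Lie type in characteristic $p$ embeds in $PGL_n(\overline{\bF}_p)$ with $n\le\max(248,2\rho+5)$. Its $p$-elements therefore have order dividing $p^{\lceil\log_pn\rceil}$.

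(a) If $S$ is not large classical, put $V=U$ and $e=1$. If it is, let $e$ be the order of $q$ modulo $p$. We claim that then $n\le13ae$.

The group $SL_m(q)$ contains a block diagonal product of $t=\lfloor m/(e+2)\rfloor$ copies of the perfect group $SL_{e+2}(q)$. Each copy contains an element $\mathrm{diag}(x,\det x^{-1},1)$ of order $p$, with $x\in GL_e(q)$. These elements generate a group $(\bZ/p)^t$ which fixes a nonzero vector of $U$, and so embeds in $S$. Let $Y,Y'\le L$ be the preimages of the images in $S$ of two different copies. For $y'\in Y'$, the map $y\mapsto[y,y']$ is a homomorphism from the perfect group $Y/Z(L)$ to $Z(L)$, so it is trivial. Hence our $(\bZ/p)^t$ is the image of an abelian $p$-subgroup of $L$, and $t\le a$. It follows that $m<(a+1)(e+2)\le6ae$ and $n\le2m+3\le13ae$.

If $e=1$, let $V=\mathrm{End}(U)$. If $e>1$, then $p\nmid|Z|$, so $p$-subgroups of $S$ lift uniquely to $p$-subgroups of $\widetilde S$, and we let them act on $V=U$. In this last case, a $p$-subgroup $P$ fixes no nonzero vector in an invariant complement $W$ of $V^P$. So $q^{\dim W}\equiv1\pmod p$, and $e$ divides $\dim W$.

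In every case, therefore, $\dim V\le248a^2e$, and the codimension of $V^P$ is a positive multiple of $e$ for each $p$-subgroup $P\ne1$. This codimension is unchanged when $P$ is moved by an element of $\Aut_0(S)$. Let $\theta_0$ be the Brauer character of $V$ on $p$-elements, extended by zero. Since $p$ is not the characteristic, $\theta_0|_P$ is an ordinary character and $\langle\theta_0\rangle_P=\dim V^P$. Put
\[
\theta=\frac1{|\Aut_0(S)|}\sum_{\beta\in\Aut(S)}\theta_0\circ\beta .
\]
Then $\theta(1)-\langle\theta\rangle_P$ is the sum of the codimensions of $V^{\beta(P)}$, where $\beta$ runs over at most $6$ coset representatives. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:actions}]
By Proposition \ref{prop:steps} it suffices to bound $\lambda_p(G)$ for each $p$ dividing $|G|$. For $p$-groups the bound is Proposition \ref{prop:cost}(d). In general, $p$-subgroups map isomorphically into $G/O_{p'}(G)$. So this quotient has the same $p$-rank as $G$, and steps for it inflate to steps for $G$. We may therefore assume $O_{p'}(G)=1$.

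Let $Q=O_p(G)$, let $L$ be the central product of the components $L_1,\dots,L_k$ of $G$, and put $M=C_G(L)\geq Q$. The generalized Fitting subgroup of $G$ is $QL$, and it contains its centralizer \cite[Section 31]{Asch}. Thus $C_M(Q)=Z(QL)$. This is an abelian normal subgroup of $G$, hence a $p$-group. The automorphisms of $Q$ which are trivial on $Q/\Phi(Q)$ form a $p$-group. So the kernel of the action of $M$ on $Q/\Phi(Q)$ is a normal $p$-subgroup of $G$, and must equal $Q$. By Lemma \ref{lem:pgroup}, $M/Q$ embeds in $GL_n(p)$ with $n\le2r^2$.

Suppose first that $G$ is solvable, so that $M=G$. Since $O_p(G/Q)=1$, the group $G/Q$ acts faithfully on the direct sum of the composition factors of $\bF_p^n$. A completely reducible solvable linear group of degree $n$ has derived length at most $2\log_2(2n)$ \cite[Theorem 3.9]{MW}. Proposition \ref{prop:cost}(c) and (d) give
\[
\lambda_p(G)\le r(\mu+1)+2r\log_2(4r^2)\le r(5\log_2r+7).
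\]

Now let $G$ be arbitrary. All implied constants below are absolute. The $p$-elements of $GL_n(p)$ have order dividing $p^{\lceil\log_pn\rceil}$, so Proposition \ref{prop:cost}(b) and (d) give $c(1,M)=O(r^2)$.

We have $LM/M\cong S_1\times\dots\times S_k$, where $S_i=L_i/Z(L_i)$. Each $S_i$ has order divisible by $p$, because $O_{p'}(G)=1$. Let $a_i$ be the number attached to $L_i$ in Lemma \ref{lem:simple}. Abelian $p$-subgroups of the different $L_i$ generate an abelian $p$-subgroup of $G$, and every quotient of this subgroup has rank at most $r$. Hence
\[
k\le a_1+\dots+a_k\le r.
\]
Let $N$ be the kernel of the action of $G$ on the set of components. An element which centralizes $L/Z(L)$ centralizes the perfect group $L$. So $N/LM$ embeds in $\prod_i\Out(S_i)$, and $c(LM,N)\le3r$. The group $G/N$ embeds in the symmetric group of degree $k$, so $c(N,G)\le k\le r$ by Proposition \ref{prop:cost}(a).

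It remains to bound $c(M,LM)$. Let $M_0/M$ be the product of the $S_i$ to which Lemma \ref{lem:simple}(b) applies; then $M_0\trianglelefteq G$. An elementary abelian $p$-subgroup of $S_i$ is a quotient of a $p$-subgroup of $G$, so it has rank at most $2r^2$ by Lemma \ref{lem:pgroup}. Lemma \ref{lem:simple}(b) and Proposition \ref{prop:cost}(b) now give $c(M,M_0)=O(r^2)$.

Choose a series $M_0<M_1<\dots<M_t=LM$ in which each $M_j/M_{j-1}\cong S^u$ is the product of one $G$-orbit of the remaining factors. For such an orbit, take $a$, $e$ and $\theta$ from Lemma \ref{lem:simple}(a). The function $(x_1,\dots,x_u)\mapsto\sum_i\theta(x_i)$ is invariant under $\Aut(S^u)$. Pulling it back to $M_j$ and extending by zero gives a class function $\psi$ on $G$. Let $H\in\cH(M_{j-1})$ and $K=H\cap M_j$. Then $K$ embeds in $S^u$, with projections $K_1,\dots,K_u$, and $\psi$ is positive on $K$. If $K\ne1$, then
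\[
\psi(1)-\langle\psi\rangle_K=\sum_{i=1}^u\bigl(\theta(1)-\langle\theta\rangle_{K_i}\bigr)\in\{e,2e,\dots,1488ua^2e\}.
\]
Lemma \ref{lem:count} with $T=M_j$ gives $c(M_{j-1},M_j)\le1488ua^2$. Hence
\[
c(M_0,LM)\le1488\sum_ia_i^2\le1488r^2.
\]
Adding the estimates along $1\le M\le M_0\le LM\le N\le G$, we obtain $\lambda_p(G)=O(r^2)$.
\end{proof}

\begin{remark}
For particular groups Lemma \ref{lem:count} gives much less than the general bound. For odd $p$, a Sylow $p$-subgroup of $\mathrm{Qd}(p)$ has order $p^3$, and every other nontrivial Sylow subgroup has a unique subgroup of prime order. Hence $h(\mathrm{Qd}(p))\le3$. We do not decide whether two spheres suffice.
\end{remark}

\end{document}
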